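# The Gromov–Lawson–Rosenberg conjecture in high dimensions for groups with arbitrary odd torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ have a cocompact classifying space for proper actions and an injective real Baum–Connes assembly map. We prove the unstable Gromov–Lawson–Rosenberg conjecture for Γ in all sufficiently large dimensions, provided that Γ contains no Klein four-group and its involutions have finite centralizers. No condition is imposed on the odd torsion. In particular, Rosenberg's conjecture holds in all sufficiently large dimensions for every finite group of odd order. The proof shows that, modulo manifolds with SU(2)-action, the $p$-local complex bordism of $B\Gamma$ is carried by a finite complex.

## 1. Introduction

We abbreviate "positive scalar curvature" to psc. The Gromov–Lawson–Rosenberg (GLR) conjecture for Γ in dimension $n\ge5$ says that a closed connected spin $n$-manifold $M$ with fundamental group Γ admits psc if and only if its index $\alpha(M)\in KO_n(C_r^*\Gamma)$ vanishes. Necessity is a theorem of Rosenberg [R].

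### Previous results

*Infinite groups with torsion.* Davis and Pearson [DP] proved the conjecture for cocompact Fuchsian groups. Davis–Lück [DL] and Bárcenas–Velásquez [BV] treated $\mathbb Z^k\rtimes\mathbb Z/m$, with $m$ odd and the action free away from the origin. These groups all satisfy the following condition.

**(I)** Every nontrivial finite subgroup lies in a unique maximal finite subgroup, and the latter is its own normalizer.

Hughes [Hu] proved the conjecture for groups satisfying (I) and the Baum–Connes conjecture, if the finite subgroups have odd order and periodic cohomology and $\underline E\Gamma/\Gamma$ is finite of dimension at most 9. For torsion-free groups see [JS]. Schick [Sch] disproved the conjecture for $\mathbb Z^4\times\mathbb Z/3$ in dimension 5.

*Finite groups.* The conjecture is known for the trivial group [S1], for groups with periodic cohomology [BGS], and for dihedral groups and a few further 2-groups (see [Mal]). For $(\mathbb Z/p)^r$ with $p$ odd it is known for atoral manifolds, hence for $n>r$ [BR, H1].

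For fundamental groups of odd order, Rosenberg [R] conjectured that $M$ admits psc whenever its universal cover does. Hanke [H2] proved this for atoral non-spin manifolds with abelian fundamental group, and left the spin case open.

*Stable results.* Let $B$ be a simply connected spin 8-manifold with $\hat A(B)=1$. Call $M$ *stably psc* if some $M\times B^k$ admits psc. Stolz [S2, Theorem 3.10] proved that $\alpha(M)=0$ implies that $M$ is stably psc, provided that

**(BC)** the assembly map $KO_*^\Gamma(\underline E\Gamma)\to KO_*(C_r^*\Gamma)$ is injective.

Recently Ma, Wang, Xie, Yu and Zhu [M+, Theorem 1.3] showed that, for any Γ, a spin manifold is stably psc exactly when its Dirac class vanishes in $KO_n^\Gamma(\underline E\Gamma)$.

### New results

Say that Γ has *finite type* if it has a model for $\underline E\Gamma$ with finitely many orbits of cells. Our only restriction on torsion concerns the prime 2.

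**(T)** Γ contains no $\mathbb Z/2\times\mathbb Z/2$, and every involution has finite centralizer.

This holds for Fuchsian groups, and it is vacuous if Γ has no 2-torsion.

**Theorem A.** *Let Γ have finite type and satisfy (T). There is an integer $n_0(\Gamma)$ such that the following hold for every closed connected manifold $M$ of dimension $n\ge n_0$ with fundamental group Γ.*

1. *If $M$ is spin and stably psc, then $M$ admits psc.*
2. *If $M$ is spin and Γ satisfies (BC), then $M$ admits psc if and only if $\alpha(M)=0$.*
3. *If $M$ is oriented and its universal cover is not spin, then $M$ admits psc.*

*If (T) is dropped, the existence assertions hold for some representative of $2^j[M\to B\Gamma]$, for some $j$. Moreover, (3) still holds as stated when $M$ is stably almost complex.*

For example, (2) applies to all hyperbolic groups and all virtually polycyclic groups without 2-torsion. Their finite subgroups may be nonabelian, have any rank, and have infinite centralizers. Schick's group satisfies all the hypotheses, so a dimension restriction is necessary. Combining (1) with [M+] gives an existence criterion that does not need (BC).

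**Corollary B.** *Let $G$ be a finite group.*

1. *If the GLR conjecture holds in all large dimensions for a Sylow 2-subgroup of $G$, then it does so for $G$. This includes all groups of odd order, and all groups with cyclic, quaternion or dihedral Sylow 2-subgroups.*
2. *If $|G|$ is odd, a closed connected manifold with fundamental group $G$ and dimension at least $n_0(G)$ admits psc if and only if its universal cover does.*

We do not compute $n_0$ in general, and we do not settle the conjecture for general 2-torsion. Under (I), the method of [DP] gives an explicit range. The next statement contains the Davis–Pearson theorem ($d=2$) and removes the odd order hypothesis from Hughes's theorem.

**Theorem C.** *Suppose Γ satisfies (I) and (BC), its finite subgroups have periodic cohomology, and $\underline E\Gamma/\Gamma$ is homotopy equivalent to a $d$-dimensional complex. Then the GLR conjecture holds for Γ in all dimensions $n\ge\max(5,d-4)$.*

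The main work is a structure theorem for complex bordism. Call a closed stably complex manifold *$q$-special* if it has a smooth SU(2)-action such that:

- the action lifts to the determinant line bundle of the stable tangent bundle;
- the fixed set is empty or has codimension 4;
- the stabilizers of all other points are finite of order dividing $q$.

**Theorem D.** *Let Γ have finite type and let $p$ be any prime. There are a power $q$ of $p$ and a finite complex $Y_0\to B\Gamma$ such that $MU_*(B\Gamma)_{(p)}$ is spanned over $\mathbb Z_{(p)}$ by the image of $MU_*(Y_0)$ and by classes of $q$-special manifolds.*

To prove it, we replace $B\Gamma$ by the Borel construction of a torus action and remove one maximal elementary abelian isotropy subgroup at a time. Sections 3 and 4 show that only the top local cohomology group matters in such a step. Sections 5 and 6 represent its contribution by special manifolds.

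The local cohomology spectral sequence comes from Greenlees and May [GM]; its geometry was studied by Sinha [Si]. Lemma 4.2 is modelled on the detection theorem of Henn, Lannes and Schwartz [HLS]. The root count in Lemma 3.2 is familiar from Drinfeld's level structures. Lemma 5.1 is a toric version of a result of Abouzaid and Bai [AB], which builds on ideas of Fukaya and Ono.

## 2. Equivariant complex cobordism

Fix a prime $p$. In Sections 2, 3, 4 and 6, all bordism and cobordism groups are localized at $p$. We suppress degree shifts of modules.

Let $T$ be a torus of rank $\ell$. Characters are written multiplicatively, and $k\chi$ denotes the sum of $k$ copies of the representation $\chi$. We tacitly replace compact smooth $T$-manifolds, and products of finite $T$-CW complexes, by equivalent finite $T$-CW complexes.

For a compact abelian Lie group $G$, let $MU_G$ be tom Dieck's homotopical cobordism spectrum, and put $L_G=MU_G^*(\mathrm{pt})$. We use the following facts.

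**(a)** [May, Chapters XV, XXVI, XXVIII]. The theory has restriction along homomorphisms and Thom isomorphisms for complex bundles. Hence it has Euler classes $e_V$ and Gysin sequences. Smashing with $S^{\infty\chi}$ inverts $e_\chi$ in homology. The homology and the cohomology of $T/A$ are both $L_A$. For free $T$-complexes the theory is ordinary complex (co)bordism of the quotient. In particular, with $X_{hT}=ET\times_TX$,
$$\mathcal M(X):=MU_*(X_{hT})\cong MU^T_{*+\ell}(X\times ET)$$
is an $L_T$-module on which Euler classes act by cap product.

**(b)** (Löffler, Comezaña [May, XXVIII.5.3].) The ring $L_G$ is concentrated in even degrees and is free over $MU^*$.

**(c)** (Landweber [La].) Let $v_i$ be the coefficient of $t^{p^i}$ in the $p$-series $[p](t)$, so $v_0=p$. The $v_i$ form a regular sequence, and the ideals $I_n=(v_0,\dots,v_{n-1})$ are prime, with $I_0=0$. Modulo $I_n$, the series $[p](t)$ is a series in $t^{p^n}$ with leading term $v_nt^{p^n}$. Every finitely presented $MU_*MU$-comodule has a finite filtration with quotients $MU_*/I_n$, $0\le n<\infty$.

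Let $\chi:G\to S^1$ be onto, with kernel $K$. By (b), the Gysin sequence of $S(\chi)=G/K$ is short exact and splits over $MU^*$. So for every $n$ we have an exact sequence
$$0\to L_G/I_n\xrightarrow{\,e_\chi\,}L_G/I_n\to L_K/I_n\to0.\tag{2.1}$$

Let $A\subset T$ be finite, and let $\psi_1,\dots,\psi_\ell$ be a basis of the characters of $T/A$. Iterating (2.1) gives:
$$e_{\psi_1},\dots,e_{\psi_\ell}\text{ is a regular sequence on }L_T/I_n,\text{ with quotient }L_A/I_n.\tag{2.2}$$
Thus these classes generate $J_A=\ker(L_T\to L_A)$. Write $J=J_1$. Applying this to $(S^1)^2$ and pulling back shows that
$$e_{\chi\psi^{\pm1}}\in(e_\chi,e_\psi).\tag{2.3}$$

For $\mathfrak a=(a_1,\dots,a_r)$, the local cohomology $H^*_{\mathfrak a}(N)$ is the cohomology of the Čech complex
$$N\to\bigoplus_iN[a_i^{-1}]\to\dots\to N[(a_1\cdots a_r)^{-1}].$$
It depends only on the radical of $\mathfrak a+\operatorname{Ann}N$. No Noetherian hypothesis is needed for this.

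## 3. The modules $L_A/I_n$

In this section $A$ is a finite abelian $p$-group. A module has *bounded $e$-torsion* if a single power of $e$ kills all of its $e$-power torsion. This property passes to submodules and extensions.

**Lemma 3.1.** *For every character $\chi$ of $A$, the module $L_A/I_n$ has bounded $e_\chi$-torsion.*

*Proof.* Let $\chi$ have order $q$ and kernel $K$. The extension of character groups $0\to\mathbb Z/q\to\hat A\to\hat K\to0$ is induced from an extension $0\to\mathbb Z\to\hat G\to\hat K\to0$, because $\operatorname{Ext}(\hat K,\mathbb Z)\to\operatorname{Ext}(\hat K,\mathbb Z/q)$ is onto. Dually, $\chi$ extends to a surjection $\chi:G\to S^1$ with kernel $K$, and $A=\ker\chi^q$.

Put $S=L_G/I_n$, $z=e_\chi$ and $y=e_{\chi^q}$. By (2.1), $z$ is not a zero divisor, $S/y=L_A/I_n$, and $S/z=L_K/I_n$. Put $d=q^n$ and let $k>d$. Since $L_{S^1}/z^k=MU^*(\mathbb{CP}^{k-1})$, we have in $S$
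$$y\equiv[q](z)\equiv z^dw(z)\pmod{z^k},$$
where $w$ is a polynomial whose constant term is a power of $v_n$. By (b), $v_n$ acts injectively on $S/z$. Hence $w(z)$ acts injectively on $S/z^{k-d}$.

Suppose $z^ks=ys'$. Then $w(z)s'\in z^{k-d}S$, so $s'=z^{k-d}s''$ and $z^ds=ys''$. Thus $z^d$ kills all $z$-power torsion in $S/y$. ∎

Let $E\ne1$ be an elementary abelian $p$-subgroup. Call a module *$E$-negligible* if it is killed by $e_U$ for some complex representation $U$ with $U^E=0$. This property passes to subquotients and extensions.

**Lemma 3.2.** *Let $E=A[p]=\{a:a^p=1\}$ have rank $r\ge1$, and let $J$ be the augmentation ideal of $L_A$. Then $H_J^i(L_A/I_n)$ is $E$-negligible for $i<r$.*

*Proof.* Write $A=\prod_j\mu_{q_j}\subset T'=(S^1)^r$, so that $E=T'[p]$. Let $\chi_j$ be the coordinate characters, and put $x_j=e_{\chi_j}$. By (b) and (2.2), $L_A/I_n$ is the quotient of $L_{T'}$ by the regular sequence
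$$\mathbf a=(v_0,\dots,v_{n-1},e_{\chi_1^{q_1}},\dots,e_{\chi_r^{q_r}}).$$
The sequence $x_1,\dots,x_r$ is also regular. So the only nonzero local cohomology of $L_{T'}$ at $(x)$ is in degree $r$, namely
$$\mathcal H=\operatorname{colim}_kL_{T'}/(x_1^k,\dots,x_r^k)=\operatorname{colim}_kMU^*((\mathbb{CP}^{k-1})^r).$$
It is free over $MU^*$ on the monomials $x_1^{-k_1}\cdots x_r^{-k_r}$ with all $k_j\ge1$. It is a module over the graded power series ring $R=MU^*[[x_1,\dots,x_r]]$. The Koszul resolution identifies local cohomology with Koszul cohomology:
$$H^i_J(L_A/I_n)\cong H^{n+i}(\mathbf a;\mathcal H).\tag{3.1}$$

Let $\Sigma\subset R$ be the multiplicative set of Euler classes $e_U$ with $U^E=0$. Put
$$\mathfrak b=\{s\in R:\sigma s\in(\mathbf a)\text{ for some }\sigma\in\Sigma\}.$$

*Claim: $v_0,\dots,v_{n+r-1}$ lie in the radical of $\mathfrak b+(x)$.*

Let $\mathfrak q$ be a prime containing $\mathfrak b+(x)$, and let $\mathfrak p\subset\mathfrak q$ be a prime minimal over $\mathfrak b$. Minimal primes consist of zero divisors, whereas elements of Σ are not zero divisors in $R/\mathfrak b$. So $\mathfrak p\cap\Sigma=\emptyset$.

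The set $\Lambda=\{\chi:e_\chi\in\mathfrak p\}$ is a subgroup of the character group of $T'$. It contains every $\chi_j^{q_j}$. Its elements are trivial on $E$, so they are $p$-th powers. The quotient by Λ is therefore a finite $p$-group of rank $r$. Hence there are $p^r$ characters $\psi_0,\psi_1,\dots$, distinct modulo Λ, with $\psi_i^p\in\Lambda$.

Write $[p](t)\equiv g(t^{p^n})\pmod{I_n}$, and put $z_i=e_{\psi_i}^{p^n}$. Then $g(z_i)\in\mathfrak p$. The $z_i$ are distinct modulo $\mathfrak p$, because $e_{\psi_i}-e_{\psi_j}$ is a unit times $e_{\psi_i/\psi_j}$, and $p\in\mathfrak p$ if $n>0$.

The divided differences $g[z_0,\dots,z_j]$ belong to $R$ and satisfy
$$(z_0-z_j)\,g[z_0,\dots,z_j]=g[z_0,\dots,z_{j-1}]-g[z_1,\dots,z_j].$$
By induction, all divided differences at distinct $z_i$ lie in $\mathfrak p$. Modulo $(x)$, the element $g[z_0,\dots,z_j]$ is the coefficient of $t^j$ in $g$. Taking $j=1,p,\dots,p^{r-1}$ gives $v_n,\dots,v_{n+r-1}\in\mathfrak q$. Since $I_n\subset\mathfrak b$, the claim follows.

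Choose $a\ge1$ and $s_0,\dots,s_{n+r-1}\in\mathfrak b$ with $s_j\equiv v_j^a\pmod{(x)}$. Filter $\mathcal H$ by total pole order. This filtration is exhaustive and bounded below, and $s_j$ acts as $v_j^a$ on its free graded pieces. So the $s_j$ form a regular sequence on $\mathcal H$.

Put $\mathcal H_j=\mathcal H/(s_0,\dots,s_{j-1})$, and choose $\sigma\in\Sigma$ with $\sigma s_j\in(\mathbf a)$ for all $j$. There are exact sequences
$$H^{m-1}(\mathbf a;\mathcal H_{j+1})\to H^m(\mathbf a;\mathcal H_j)\xrightarrow{\,s_j\,}H^m(\mathbf a;\mathcal H_j).$$
The ideal $(\mathbf a)$ kills Koszul cohomology. So σ maps the middle group into the image of the left group. Induction on $m$ shows that $\sigma^{m+1}$ kills $H^m(\mathbf a;\mathcal H_j)$ whenever $m+j<n+r$. Take $j=0$ and apply (3.1). ∎

## 4. Finite torus complexes

Let $\mathcal A$ be a finite set of finite $p$-subgroups of $T$, closed under passing to subgroups. For $A\in\mathcal A$, let $\mathcal X_A$ be the class of finite pointed $T$-CW complexes whose stabilizers, away from the base point, belong to $\mathcal A$ and contain $A$. Write $\mathcal D(X)=\widetilde{MU}{}_T^*(X)$.

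A pointed complex is *pure of type $A$* if it has the form $Z/Z'$, where $(Z,Z')$ is a pair of finite free $T/A$-complexes.

**Lemma 4.1.** *If $X$ is pure of type $A$, then $\mathcal D(X)$ has a finite filtration by $L_T$-submodules with quotients of the form $L_A/I_n$.*

*Proof.* Let $(\bar Z,\bar Z')$ be the orbit pair, with trivial $T$-action. By (b),
$$MU_T^*(\bar Z,\bar Z')=MU^*(\bar Z,\bar Z')\otimes_{MU^*}L_T.$$
Let $F^s$ denote the skeleton filtration. Its quotients on $MU^*(\bar Z,\bar Z')$ are finitely presented comodules, by coherence of $MU^*$ and Spanier–Whitehead duality. Refine this filtration using (c), and tensor with $L_T$. This gives a finite filtration of $MU_T^*(\bar Z,\bar Z')$ with quotients $L_T/I_n$.

Let $\psi_1,\dots,\psi_\ell$ be a basis of the characters of $T/A$. Then $Z$ is the fibre product over $\bar Z$ of the equivariant circle bundles $Z/\ker\psi_j$. Restriction to the 0-skeleton shows that their Euler classes $\varepsilon_j$ satisfy
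$$\varepsilon_j-1\otimes e_{\psi_j}\in F^1MU^*(\bar Z)\otimes L_T.$$
So $\varepsilon_j$ preserves our filtration and acts on its quotients as $e_{\psi_j}$. By (2.2), the $\varepsilon_j$ form a regular sequence on $MU_T^*(\bar Z,\bar Z')$, and the quotient is filtered by modules $L_A/I_n$. The Gysin sequences identify this quotient with $MU_T^*(Z,Z')$. ∎

**Lemma 4.2.** *For each $X\in\mathcal X_A$ there is a map $Z\to X$ with $\mathcal D(X)\to\mathcal D(Z)$ injective, where $Z$ is a finite wedge of pure complexes whose types belong to $\mathcal A$ and contain $A$.*

*Proof.* Use downward induction on $A$. For any $X\in\mathcal X_A$ put
$$K(X)=\ker\Big(\mathcal D(X)\to\bigoplus_{A'\in\mathcal A,\ A'\supsetneq A}\mathcal D(X^{A'})\Big).$$
The lemma holds for each $X^{A'}$ by induction. So it suffices to detect $K(X)$ on a pure complex of type $A$.

*Step 1: if $\psi$ is trivial on $A$, then a power of $e_\psi$ kills $K(X)$.*

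Let $\mathfrak p$ be a prime of $L_T$ containing the annihilator of $K(X)$. By (2.3), the characters $\chi$ with $e_\chi\in\mathfrak p$ form a group. They are therefore exactly the characters trivial on some closed subgroup $S\subset T$.

The product of the ideals $J_C$, taken over the cells $T/C\times D^j$ of $X$ other than the base point, kills $\mathcal D(X)$. So $J_C\subset\mathfrak p$ for one such $C$, and $S\subset C$.

Suppose $S\not\subset A$, and put $A'=SA$. Then $A'\subset C$, so $A'\in\mathcal A$. The module $K(X)$ lies in the image of $\mathcal D(X/X^{A'})$. The same argument now gives $S\subset C'$ for the stabilizer $C'$ of some cell outside $X^{A'}$. But $A\subset C'$, so $A'\subset C'$, a contradiction. Hence $S\subset A$ and $e_\psi\in\mathfrak p$. This proves Step 1.

*Step 2: for such $\psi$ and every $X\in\mathcal X_A$, the module $\mathcal D(X)$ has bounded $e_\psi$-torsion.*

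By induction, $\mathcal D(X)/K(X)$ embeds in the cohomology of a finite wedge of pure complexes. That module has bounded $e_\psi$-torsion by Lemmas 4.1 and 3.1. Now use Step 1.

*Step 3.* Let $\psi_1,\dots,\psi_\ell$ be a basis of the characters of $T/A$. Set $X_0=X$ and $X_j=X_{j-1}\wedge S(k_j\psi_j)_+\in\mathcal X_A$. The kernel of $\mathcal D(X_{j-1})\to\mathcal D(X_j)$ is $e_{\psi_j}^{k_j}\mathcal D(X_{j-1})$. By Step 2 we can choose the $k_j$ successively so that this kernel contains no nonzero $e_{\psi_j}$-power torsion.

By Step 1, $K(X)$ then injects into $\mathcal D(X_\ell)$. The complex $X_\ell$ is pure of type $A$, since $T/A$ acts freely on $\prod_jS(k_j\psi_j)$. ∎

**Proposition 4.3.** *Let $X$ be a finite $T$-complex whose stabilizers are finite $p$-groups. Let $E$ be maximal among the elementary abelian $p$-subgroups with $X^E\neq\emptyset$, and suppose its rank $r$ is positive. Then $H_J^i(MU_*^T(X^E))$ is $E$-negligible for $i<r$.*

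*Proof.* Let $\mathcal A$ consist of all subgroups of stabilizers of $X$. By maximality, every $A\in\mathcal A$ containing $E$ has $A[p]=E$.

We first show, by induction on $i<r$, that $H^i_J(\mathcal D(Y))$ is $E$-negligible for all $Y\in\mathcal X_E$. This is trivial for $i<0$. Take $Z\to Y$ as in Lemma 4.2. Its mapping cone $C$ belongs to $\mathcal X_E$, and
$$0\to\mathcal D(Y)\to\mathcal D(Z)\to\mathcal D(C)\to0$$
is exact. Hence so is
$$H_J^{i-1}(\mathcal D(C))\to H_J^i(\mathcal D(Y))\to H_J^i(\mathcal D(Z)).$$
The left term is negligible by induction. The right term is negligible by Lemmas 4.1 and 3.2, since characters of subgroups extend to $T$. This completes the induction.

The finite $T/E$-complex $X^E$ is an equivariant Euclidean neighbourhood retract. So it is a retract of a compact invariant codimension zero submanifold $P$ of a complex representation of $T/E$. The retraction shows that the stabilizers of $P$ belong to $\mathcal A$. Thus $P/\partial P\in\mathcal X_E$.

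Equivariant Atiyah duality [May, Chapter XVI] and the Thom isomorphism give $MU^T_*(P)\cong\mathcal D(P/\partial P)$ as $L_T$-modules. The module $MU_*^T(X^E)$ is a direct summand of this one. ∎

## 5. Geometric null-bordisms

Equivariant transversality fails in general. A null-homotopy in $MU_T$ therefore does not directly provide a manifold. The next lemma supplies one. It holds integrally.

**Lemma 5.1.** *Let $X$ be a $T$-CW complex with finite stabilizers. Suppose $x\in MU_n(X_{hT})$ maps to zero in $MU^T_{n+\ell}(X)$. Then there are a compact smooth $T$-manifold $W$, a $T$-map $W\to X$, and an equivariant isomorphism*
$$TW\oplus\xi\cong\eta\oplus\mathbb R^{n+\ell+1},$$
*with $\xi$ and $\eta$ complex $T$-bundles, such that $T$ acts freely on $\partial W$ and $\partial W/T$ represents $\pm x$.*

*Proof.* Put $j=n+\ell$. Represent $x$ by a $T$-map
$$f_0:S^V\wedge S^j\to\operatorname{Th}(\gamma)\wedge(X\times ET)_+.$$
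Here $V=\mathbb C^d$ is a faithful diagonal representation, and γ is the tautological bundle over a Grassmannian of a representation $U=\bigoplus_i\chi_i$. After enlarging $V$ and $U$, the composite of $f_0$ with the projection to $\operatorname{Th}(\gamma)\wedge X_+$ has a null-homotopy.

Let $O\subset V\times\mathbb R^j\times[0,1)$ be the open set on which this homotopy avoids the base point. On $O$ it consists of equivariant maps
$$O\to X,\qquad \Pi:O\to\operatorname{End}(U),\qquad s:O\to U.$$
Here Π is a projection, $\Pi s=s$, and $s^{-1}(0)$ is compact. We may assume that Π and $s$ are smooth. The stabilizers of $O$ are finite, and they are trivial on $\partial O$.

Let $V^\circ\subset V$ be the Zariski open set of points with finite stabilizer. For a character χ put
$$Z_\chi=\{v\in V^\circ:\chi|_{T_v}\ne1\}.$$
A function $h$ has *weight* χ if $h(\tau v)=\chi(\tau)h(v)$ for $\tau\in T$. The components $s_i$ and $\Pi_{ik}$ have weights $\chi_i$ and $\chi_i/\chi_k$.

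*Step 1: a preliminary homotopy.* Precompose all maps with $\rho(v)=(\beta(|v_k|)v_k)_k$, where $\beta:[0,\infty)\to[0,1]$ is smooth, zero near 0, and one near infinity. The map ρ is properly $T$-homotopic to the identity. If $v'$ is sufficiently near $v$, then $T_v$ fixes $\rho(v')$. So we may assume that
$$s_i=0\text{ near the points over }Z_{\chi_i},\qquad\Pi_{ik}=0\text{ near the points over }Z_{\chi_i/\chi_k}.\tag{5.1}$$

*Step 2: monomial ideals.* The variety $V^\circ$ is covered by the charts $V_S=\{v:v_k\ne0\text{ for }k\in S\}$ for which the weights of the $v_k$, $k\in S$, span a subgroup of finite index in the character group. On $V_S$, let $\mathcal I_\chi$ be the ideal generated by the regular Laurent monomials of weight χ.

For each $k\notin S$ there is an invariant monomial of the form $v_k^m u$, with $m>0$ and $u$ a Laurent monomial in the variables of $S$. Multiplying by these invariant monomials clears denominators. It follows that the ideals agree on overlaps and define a coherent ideal sheaf $\mathcal I_\chi$. It is nonzero because $V$ is faithful.

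If $\chi/\psi$ is trivial on $T_v$, it is the weight of a Laurent monomial that is invertible at $v$. Hence
$$\mathcal I_\chi=\mathcal I_\psi\text{ off }Z_{\chi/\psi},\qquad\mathcal I_\chi=\mathcal O\text{ off }Z_\chi.\tag{5.2}$$

Blow up $\prod_i\mathcal I_{\chi_i}$, normalize, and take a toric resolution. We obtain a proper equivariant birational map $\pi:\tilde V\to V^\circ$ with $\tilde V$ smooth. It is an isomorphism over the free locus, and each $\mathcal I_{\chi_i}$ becomes an invertible ideal $\mathcal O(-\Delta_i)$.

Locally, this ideal is generated by one of the monomials of weight $\chi_i$. That monomial is an invariant nonvanishing local section of $U_i'=\chi_i\otimes\mathcal O(-\Delta_i)$. Thus every stabilizer in $\tilde V$ acts trivially on the corresponding fibre of $U'=\bigoplus_iU_i'$.

*Step 3: transversality.* Let $\tilde O$ be the preimage of $O$ under π. The natural map $U'\to U$ is an isomorphism off the divisors $\Delta_i$. By (5.1) and (5.2), $s$ and Π lift to a smooth section $s'$ and a smooth endomorphism $\Pi'$ of $U'$ over $\tilde O$. By density, $\Pi'$ is a projection and $\Pi's'=s'$.

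Thus $s'$ is an invariant section of $\xi=\operatorname{im}\Pi'$. Its zero set is compact because π is proper.

Stabilizers act trivially on the fibres of ξ. By the slice theorem, compactly supported invariant sections therefore span every fibre. Sard's theorem gives a compactly supported invariant perturbation of $s'$ that is transverse to zero, also on the boundary. Let $W$ be its zero set, and let $\eta=T\tilde V|_W$.

Since $\partial O$ is free, neither the space nor the bundle was changed there. So $\partial W$ is a transverse zero set for $f_0$, and its quotient represents $\pm x$. ∎

## 6. Proof of Theorem D

**Proposition 6.1.** *The conclusion of Theorem D holds with $B\Gamma$ replaced by $X_{hT}$, for any finite $T$-complex $X$ with finite stabilizers.*

*Proof.* We use the Gysin identity
$$\operatorname{im}\big(\mathcal M(X\times S(U))\to\mathcal M(X)\big)=\ker e_U.\tag{6.1}$$

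*Step 1: reduction to $p$-groups.* Let $q$ be a power of $p$ that kills the Sylow $p$-subgroups of all stabilizers. For a coordinate character χ of $T$, the restriction of $\chi^q$ to any stabilizer $A$ has order prime to $p$. Its Euler class therefore vanishes $p$-locally on $BA$.

Induction over cells shows that $e_{\chi^q}$ acts nilpotently on $\mathcal M(X)$. By (6.1), we may replace $X$ by $X\times S(k\chi^q)$ for large $k$. After doing so for each coordinate, all stabilizers lie in $T[q]$.

We now fix $q$ and induct on the number of nontrivial elementary abelian subgroups that fix a point of $X$. If there are none, then $X$ is free and $X_{hT}$ is equivalent to a finite complex. Otherwise let $E$ be a maximal one, of rank $r$. Put $\mathcal N=MU_*^T(X^E)$.

*Step 2: a divisible submodule.* Choose characters $\chi_1,\dots,\chi_r$ of $T$ that restrict to a basis of $\hat E$, and put $e_j=e_{\chi_j}$. Every stabilizer $A$ of $X^E$ has $A[p]=E$. So the $\chi_j$ are jointly injective on $A$, and they generate $\hat A$.

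Given any character ψ, choose for each cell of $X^E$ a Laurent monomial $\psi_A$ in the $\chi_j$ that agrees with ψ on the stabilizer $A$ of that cell. The product of the classes $e_{\psi/\psi_A}$ kills $\mathcal N$. By (2.3), $e_\psi$ lies in the radical of $(e_1,\dots,e_r)+\operatorname{Ann}\mathcal N$. Hence
$$H_J^*(\mathcal N)\cong H^*_{(e_1,\dots,e_r)}(\mathcal N).$$

In particular, $e_1$ acts surjectively on $H_J^r(\mathcal N)$. Any character nontrivial on $E$ can serve as $\chi_1$. So $e_U$ acts surjectively on $H_J^r(\mathcal N)$ whenever $U^E=0$.

The space $X^E\times\prod_jS(\infty\chi_j)$ is free, so it is equivalent to $X^E\times ET$. Smash together the fibre sequences
$$S(\infty\chi_j)_+\to S^0\to S^{\infty\chi_j}.$$
This gives a finite filtration, and a spectral sequence of $L_T$-modules whose first page is the Čech complex:
$$H^i_J(\mathcal N)\Longrightarrow\mathcal M(X^E),\qquad0\le i\le r.$$

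Let $\mathcal T\subset\mathcal M(X^E)$ be the image of the iterated boundary map from $\mathcal N[(e_1\cdots e_r)^{-1}]$. It is a quotient of $H^r_J(\mathcal N)$. The module $\mathcal M(X^E)/\mathcal T$ is filtered by subquotients of the $H^i_J(\mathcal N)$ with $i<r$. It is therefore $E$-negligible by Proposition 4.3.

The relative group $\mathcal M(X,X^E)$ is also $E$-negligible. Indeed, for each cell outside $X^E$, some character is trivial on its stabilizer and nontrivial on $E$.

Let $\mathcal T'$ be the image of $\mathcal T$ in $\mathcal M(X)$. We have shown that $e_U\mathcal M(X)\subset\mathcal T'=e_U\mathcal T'$ for some $U$ with $U^E=0$. Consequently
$$\mathcal M(X)=\mathcal T'+\ker e_U.\tag{6.2}$$

*Step 3: special manifolds.* Put $X'=X^E\times\prod_{j\ge2}S(\infty\chi_j)$, so that $\mathcal M(X')=\mathcal M(X^E)$. Every element of $\mathcal T$ is in the image of the boundary map for $\chi_1$. It therefore maps to zero in $MU_*^T(X')$.

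Let $x\in\mathcal T$. After multiplying $x$ by an integer prime to $p$, Lemma 5.1 applies to $e_1^2x\in\mathcal T$. It gives $W\to X'$ with $[\partial W/T]=\pm e_1^2x$. Since $W$ maps to $X'$, the character $\chi_1$ is injective on every stabilizer of $W$.

Choose a smooth invariant function $t:W\to[0,\infty)$ with $t^{-1}(0)=\partial W$ and $dt\ne0$ there. Define
$$\hat N=\{(w,v)\in W\times\mathbb C^2:|v|^2=t(w)\},$$
where $T$ acts on $\mathbb C^2$ through the scalar $\chi_1$. This is a closed smooth manifold. The $T$-action is free where $v\ne0$ by the injectivity just noted, and where $v=0$ because $\partial W$ is free. So $N=\hat N/T$ is a closed stably complex manifold over $X_{hT}$.

The standard action of SU(2) on $\mathbb C^2$ induces an action on $N$ and on its determinant line bundle. The fixed set is $\partial W/T$, of codimension 4. If $v\ne0$, the stabilizer of $[w,v]$ is isomorphic to $\chi_1(T_w)$, which is cyclic of order dividing $q$. Thus $N$ is $q$-special.

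The coordinate $v$ is a transverse section of the bundle over $N$ associated with $2\chi_1$. Its zero set is $\partial W/T$. Therefore $e_1^2[N]=\pm e_1^2x$, and $x\mp[N]\in\ker e_1^2$.

*Step 4: conclusion.* By (6.1), (6.2) and Step 3, $\mathcal M(X)$ is spanned by $q$-special manifolds and the image of $\mathcal M(X\times S(U\oplus2\chi_1))$. The complex $X\times S(U\oplus2\chi_1)$ maps to $X$ and has no $E$-fixed point. So the induction hypothesis applies to it. ∎

*Proof of Theorem D.* By Lück and Oliver [LO, §2], a cocompact model for $\underline E\Gamma$ carries a Hermitian Γ-vector bundle whose fibres are nonzero multiples of the regular representations of the stabilizers. Let $\ell$ be its rank.

The group Γ acts freely on the unitary frame bundle. The quotient $X$ is a finite $U(\ell)$-complex with finite stabilizers, and $X_{hU(\ell)}\simeq B\Gamma$. For a maximal torus $T$, the map $X_{hT}\to X_{hU(\ell)}$ is a flag bundle. It is onto in $MU_*$ by the projective bundle theorem. Now apply Proposition 6.1. ∎

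## 7. Positive scalar curvature

Let $(\Omega,h)$ denote either $(\Omega^{\rm Spin},ko)$ or $(\Omega^{SO},H(-;\mathbb Z))$. Let $\delta:\Omega\to h$ be the usual orientation. Let $\Omega^+_*(Y)$ be the submodule of classes with psc representatives, and put
$$Q_*(Y)=\delta\Omega_*(Y)\big/\delta\Omega_*^+(Y).$$
Since $\Omega_*\to h_*$ is onto, this is a module over the Noetherian ring $h_*$. After localizing at 2, the map δ is onto for every $Y$. This follows from [ABP] in the spin case, and from the Eilenberg–Mac Lane splitting of $MSO_{(2)}$ in the oriented case.

We use two existence theorems.

**Jung–Stolz** ([RS, Theorem 4.11]; see also [F]). Let $M$ be closed and connected, of dimension $n\ge5$, with fundamental group Γ. Suppose $M$ is spin, respectively oriented with non-spin universal cover. Then $M$ admits psc if and only if its class in the corresponding group $Q_n(B\Gamma)$ vanishes.

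**Lawson–Yau** [LY]. A closed connected manifold with a nontrivial smooth SU(2)-action admits psc.

In particular, special manifolds admit psc.

**Proposition 7.1.** *If Γ has finite type and $p$ is odd, then $Q_*(B\Gamma)_{(p)}$ is finitely generated over $(h_*)_{(p)}$.*

*Proof.* Take $q$ and $Y_0$ from Theorem D. Let $N$ be a closed stably complex manifold with determinant line bundle $K$. Following the Conner–Floyd construction, let $\Theta(N)\subset N\times\mathbb{CP}^1$ be the zero set of a transverse section of $K^q\boxtimes\mathcal O(2)$. Its determinant line bundle is $K^{1-q}$, which has the square root $K^{(1-q)/2}$. So $\Theta(N)$ has a spin structure.

Applying this construction also to bordisms gives a natural homomorphism
$$\Theta:MU_*(Y)\to\Omega_*^{\rm Spin}(Y).$$
If $N$ has an SU-structure, then $\Theta[N]=2[N]$. The map $MSp\to MSpin$ is an equivalence away from 2, and it factors through $MSU$. Hence Θ is onto after localizing at $p$.

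Suppose $N$ is $q$-special. Every stabilizer of the SU(2)-action on $N\times\mathbb{CP}^1$ acts trivially on the fibre of $K^q\boxtimes\mathcal O(2)$. As in Step 3 of Lemma 5.1, we can choose the transverse section to be invariant. Its zero set has codimension 2, while the fixed set has codimension 4. So SU(2) acts nontrivially on every component of $\Theta(N)$, and $\Theta(N)$ admits psc.

Theorem D now gives
$$\Omega_*(B\Gamma)_{(p)}=\Omega^+_*(B\Gamma)_{(p)}+\operatorname{im}\Omega_*(Y_0)_{(p)}$$
for spin bordism. The same holds for oriented bordism, since the two theories agree at $p$. Thus $Q_*(B\Gamma)_{(p)}$ is a subquotient of the finitely generated module $h_*(Y_0)_{(p)}$. ∎

**Proposition 7.2.** *The module $Q_*(B\Gamma)_{(2)}$ is finitely generated if Γ has finite type and satisfies (T). In the spin case, the same holds for a finite group whose Sylow 2-subgroup satisfies the GLR conjecture in all large dimensions.*

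*Proof.* If $G$ is finite with Sylow 2-subgroup $P$, the transfer shows that $Q_*(BP)_{(2)}\to Q_*(BG)_{(2)}$ is onto.

By surgery, each class in $\Omega_n^{\rm Spin}(BP)$, $n\ge5$, has a connected representative that induces an isomorphism on fundamental groups. So if $P$ satisfies the GLR conjecture in large dimensions, the index map
$$Q_*(BP)\to\bigoplus_{n\ge0}KO_n(\mathbb R[P])$$
is injective in large degrees. Its target is finitely generated over $ko_*$, and each $Q_n(BP)$ is a finitely generated group. This proves the second assertion. By [BGS], it applies when $P$ is cyclic or generalized quaternion.

For these $P$, the oriented groups $Q_n(BP)$ vanish for $n\ge2$. Indeed, the homology in positive even degrees is zero. In odd degrees it is generated by spherical space forms of $P$ and of its cyclic subgroups. For quaternion groups in degrees $4k+1$, this follows by periodicity from the fact that cyclic subgroups generate $H_1$.

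Now let Γ satisfy (T). Its finite 2-subgroups are then cyclic or generalized quaternion. Let $X$ be a cocompact model for $\underline E\Gamma$, and let $X_2$ be the subcomplex of points whose stabilizers have even order. Consider the Γ-map $\coprod_\tau X^\tau\to X_2$, where τ runs over all involutions.

A stabilizer $F$ of even order has one conjugacy class of involutions. Over the orbit $\Gamma/F$, the induced map of Borel constructions is therefore $BC_F(\tau)\to BF$. This is a 2-local homology equivalence because $F$ has 2-rank one [Br, X.7]. Each $X^\tau$ is contractible. Induction over cells thus gives a 2-local homology equivalence
$$\coprod_{(\tau)}BC_\Gamma(\tau)\to(X_2)_{h\Gamma},$$
where the union is over the finitely many conjugacy classes of involutions.

The stabilizers outside $X_2$ have odd order. So the pair $(B\Gamma,(X_2)_{h\Gamma})$ has the 2-local homology of the finite pair $(X/\Gamma,X_2/\Gamma)$. Hence
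$$\bigoplus_{(\tau)}h_*(BC_\Gamma(\tau))_{(2)}\to h_*(B\Gamma)_{(2)}$$
has finitely generated cokernel. Since δ is onto at 2, the same is true with $Q$ in place of $h$. The groups $C_\Gamma(\tau)$ are finite and are covered by the first part of the proof. ∎

*Proof of Theorem A.* The group Γ has finitely many conjugacy classes of finite subgroups. Let $m$ be an even common multiple of their orders. The map $B\Gamma\to\underline E\Gamma/\Gamma$ is a $\mathbb Z[1/m]$-homology equivalence to a finite complex. So $Q_*(B\Gamma)[1/m]$ is finitely generated.

By Propositions 7.1 and 7.2, $Q_*(B\Gamma)_{(p)}$ is finitely generated for each $p\mid m$. Choose finitely many elements that generate all these localizations. They generate $Q_*(B\Gamma)$ itself.

In the oriented case $h_*=\mathbb Z$ is concentrated in degree zero. So $Q_n(B\Gamma)=0$ for large $n$, and the Jung–Stolz theorem gives (3).

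In the spin case, let $b=\delta[B]\in ko_8$. Since $ko_*$ is Noetherian, the $b$-power torsion submodule of $Q_*(B\Gamma)$ is finitely generated. It is therefore a finitely generated module over some $ko_*/b^k$, and it vanishes in large degrees. A stably psc manifold defines an element of this submodule. The Jung–Stolz theorem gives (1). Assertion (2) follows from (1) and the theorems of Stolz and Rosenberg quoted in Section 1.

Without (T), the same argument applies to $Q_*(B\Gamma)[1/2]$. It shows that the class of $M$ in $Q_n$ is killed by some $2^j$. By surgery, $2^j[M\to B\Gamma]$ has a connected representative with fundamental group Γ, and with non-spin universal cover in case (3). The Jung–Stolz theorem applies to this representative.

Finally, Theorem D holds at every prime, and special manifolds admit psc. So the image of $MU_*(B\Gamma)$ in the oriented group $Q_*(B\Gamma)$ is finitely generated without assuming (T). It therefore vanishes in large degrees, which proves the last assertion. ∎

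*Proof of Corollary B.* Finite groups have finite type and satisfy (BC). Part (1) follows from the proof above, using the second assertion of Proposition 7.2. The examples come from [BGS] and [Mal].

For (2), a psc metric on $M$ lifts to the universal cover $\tilde M$. Conversely, suppose $\tilde M$ admits psc. Since $|G|$ is odd, $M$ is orientable, and it is spin exactly when $\tilde M$ is. The non-spin case is Theorem A(3).

In the spin case, $\widetilde{KO}_n(BG)$ is odd torsion, while $KO_n$ and $KO_n(\mathbb R[G])$ have no odd torsion. So $\alpha(M)$ and $\alpha(\tilde M)$ depend only on the component $a\in KO_n$ of the Dirac class of $M$. We have $|G|a=\alpha(\tilde M)=0$, so $a=0$ and $\alpha(M)=0$. Apply Theorem A(2). ∎

## 8. Proof of Theorem C

We follow the diagram chase of [DP]. By (I) and [LW, §2], there is a model $X$ for $\underline E\Gamma$ that is free away from a discrete set $S=\coprod_i\Gamma/F_i$. Here the $F_i$ represent the conjugacy classes of nontrivial maximal finite subgroups. Write $\bar X$ and $\bar S$ for the quotients by Γ. There is a commutative diagram with exact rows
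$$
\begin{array}{ccccccc}
ko_{n+1}(\bar X,\bar S)&\to&\bigoplus_i ko_n(BF_i)&\to&ko_n(B\Gamma)&\to&ko_n(\bar X,\bar S)\\
\downarrow&&\downarrow&&\downarrow&&\downarrow\\
KO_{n+1}(\bar X,\bar S)&\to&\bigoplus_iKO_n(\mathbb R[F_i])&\to&KO_n^\Gamma(X)&\to&KO_n(\bar X,\bar S).
\end{array}
$$

The cofibre $KO/ko$ has homotopy only in degrees at most $-4$. So $(KO/ko)_{n+1}(\bar X,\bar S)=0$ for $n\ge\max(5,d-4)$. The first vertical map is therefore onto, and the last is injective.

Suppose $\alpha(M)=0$. By (BC), $\delta[M]$ maps to zero in $KO_n^\Gamma(X)$. A diagram chase shows that it comes from finitely many classes $y_i\in ko_n(BF_i)$ of index zero.

Each $y_i$ lifts to spin bordism. At 2 this follows from [ABP]. At an odd prime, the transfer reduces it to a cyclic Sylow subgroup, for which both Atiyah–Hirzebruch spectral sequences collapse. By surgery and [BGS], the lifts have psc representatives. Hence $\delta[M]\in\delta\Omega_n^+(B\Gamma)$, and $M$ admits psc by the Jung–Stolz theorem. ∎
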